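\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\proofname}{\normalfont\textbf{Proof}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}

\begin{document}

\begin{center}
{\Large\bf Gray Codes for Large Sign-Balanced Posets}\\[.15in]
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction.}

Let $P$ be a finite poset. We regard a \emph{linear extension} of $P$ as a word that lists the elements of $P$, with $x$ before $y$ whenever $x<y$. Write $\cL(P)$ for the set of these words and $e(P)$ for their number. The \emph{transposition graph} $G(P)$ has vertex set $\cL(P)$, two words being adjacent if they differ by interchanging two letters. A Hamilton path of $G(P)$ is called a \emph{Gray code} for $P$.

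Once $P$ is labelled, every word has a sign $\pm1$. Let $\sigma(W)$ be the sum of the signs in a set $W$ of words. The number $\sigma(P)=\sigma(\cL(P))$ is the \emph{imbalance} of $P$, and $P$ is \emph{sign-balanced} if $\sigma(P)=0$. Signs alternate along a Gray code, so one can exist only if $|\sigma(P)|\le1$. This obstruction led Ruskey \cite{rus88,rus92} to study sign-balanced posets, and he conjectured that every such poset has a Gray code. We show that for large posets there is no other obstruction.

\begin{theorem}\label{main}
There is a constant $e_0$ such that a poset $P$ with $e(P)\ge e_0$ has a Gray code if and only if $|\sigma(P)|\le 1$.
\end{theorem}

Deleting an element comparable with all the others does not change $G(P)$. Up to such deletions only finitely many posets have $e(P)<e_0$, so Ruskey's conjecture has at most finitely many exceptions. Our proof does not compute $e_0$, and it leaves open whether there are any exceptions.

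The conjecture was known for special classes; see the surveys \cite{mut,sav}. Ruskey \cite{rus92} settled disjoint unions of chains. Pruesse and Ruskey \cite{pr91} treated ranked posets in which each nonmaximal element has at least two upper covers, and Stachowiak \cite{sta92} treated further disjoint unions. For arbitrary $P$, Pruesse and Ruskey \cite{pr94} showed that the product of $G(P)$ with an edge is Hamiltonian. Recently Verhoeff \cite{ver} proved Lehmer's conjecture, a related statement about unions of chains that need not be balanced.

Many more posets are known to be sign-balanced. Stanley \cite{stan} gave several general criteria. One of them applies to each partition whose $2$-core has more than one square, and so to almost all partitions. An $m\times n$ rectangle with $m,n>1$ and $m\equiv n\pmod 2$ is sign-balanced by results of Ruskey \cite{rus92} and White \cite{whi}. Theorem~\ref{main} turns every result of this kind into a Gray code, as in the following instance.

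\begin{corollary}
For all but finitely many of the shapes just mentioned, the standard Young tableaux of that shape can be listed so that consecutive tableaux differ by interchanging two entries.
\end{corollary}

The imbalance is $\#$P-hard to compute \cite{sta97}, and our proof makes no use of the reason why it is small. We divide nearly all of $G(P)$ into rectangular grids of constant size, very few of which have odd order. A network flow then carries the surplus of the odd grids of one sign to those of the other. Section~\ref{s:lines} provides the grids, Section~\ref{s:iso} the inequality behind the flow, and Section~\ref{s:tubes} the means of turning a flow into a path. Section~\ref{s:large} divides large posets into two classes. The first is treated in Section~\ref{s:two} and the second in Sections~\ref{s:bricks} and~\ref{s:flow}.

\section{Lines and cuts.}\label{s:lines}

Write $x\parallel y$ if $x$ and $y$ are incomparable. The \emph{range} of $x$ is the number of $y\parallel x$. An element of positive range is \emph{loose}, and $s(P)$ is the number of loose elements. A \emph{jump} of $v\in\cL(P)$ is a pair of consecutive incomparable letters, and $j(v)$ is the number of jumps. Thus $j(v)$ is the degree of $v$ in the connected spanning subgraph $A(P)\subseteq G(P)$ formed by the adjacent transpositions. An \emph{$x$-line} consists of all linear extensions that give one fixed word, its \emph{base}, when $x$ is deleted. It is a path of $A(P)$.

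``Ideal'' means order ideal. A \emph{cut} of $P$ is a family $\cD$ of ideals, closed under passing to smaller ideals, with $\emptyset\in\cD$ and $P\notin\cD$. Suppose that $I\in\cD$ and that $I+z$ is an ideal not in $\cD$, and put $F=P-I-z$. The \emph{slab} $(I,z,F)$ is the set of words $bzf$ with $b\in\cL(I)$ and $f\in\cL(F)$. The slabs partition $\cL(P)$. We shall often use the fact that a product of paths has a Hamilton path.

\begin{lemma}\label{line}
If $j=j(v)\ge1$, then some element has range at least $s(P)/2j$, and $v$ lies on a line with at least $s(P)/2j^2$ edges.
\end{lemma}

\begin{proof}
The jumps divide $v$ into chains. A loose element is incomparable with the top of an earlier chain or the bottom of a later one. Up to duality, then, some $x$ is incomparable with at least $s(P)/2j$ later letters. These letters form at most $j$ runs in $v$. Each run is preceded by a letter $\ge x$, which can slide through the whole run.
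\end{proof}

\begin{lemma}\label{grid}
The set $\cL(P)$ can be partitioned into paths $X$ of $A(P)$ such that $\#X\ge2^{j(v)/4}$ for all $v\in X$. In particular $\#X\ge2$ unless $P$ is a chain.
\end{lemma}

\begin{proof}
Let $\cD$ consist of $\emptyset$ and the ideals that become chains on deleting a suitable maximal element. If $P\in\cD$, then $\cL(P)$ is one line and $j\le2$ on it. Otherwise $\cD$ is a cut. In each slab $I$ is not a chain, so $\cL(I)$ is a line with at least two vertices, and $j(bzf)\le j(f)+4$. Apply induction to $F$.
\end{proof}

Consider next the triangle $\{(p,q)\in\mathbb Z^2:0\le p\le q\le m\}$ in the square lattice. For odd $m$ it is partitioned by the paths
\begin{equation}\label{tri}
X_i:\ (i,i),(i,i+1),\dots,(i,m-i),(i+1,m-i),(i+1,m-i+1),\dots,(2i,m),(2i+1,m),
\end{equation}
where $0\le i<m/2$. Each has $m+2$ vertices. For even $m$ we first remove the side $p=0$. In both cases all the paths have at least $m+1$ vertices.

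\begin{proposition}\label{long}
There is an absolute constant $\gamma>0$ such that every $\cL(P)$ can be partitioned into paths $X$ of $G(P)$ with $\#X\ge\gamma\,s(P)\,2^{j(v)/24}$ for all $v\in X$.
\end{proposition}

\begin{proof}
Fix $x\in P$. Let $D,U,N$ be the sets of elements below, above, and incomparable with $x$, and put $r=\#N$. Call a set of linear extensions \emph{$c$-good} if it splits into paths $X$ with $\#X\ge c(r+9)2^{j(v)/12}$ for $v\in X$. By Lemma~\ref{line} it suffices to show that $\cL(P)$ is $c$-good for an absolute constant $c>0$. We use two reductions.

(R1) Consider a class of words $v=bzf$, where $z$ is fixed, $f$ ranges over $\cL(F)$ with $x\in F$, and $b$ ranges over the product of $\cL(J)$ and a path with $\ell$ vertices. Suppose that $\ell\ge\max(2,\#J+1)$, that $x$ has range $r'\ge r-\#J-2$ in $F$, and that $j(v)\le j(v|_J)+j(f)+6$. If $\cL(F)$ is $c$-good, then so is the class. This follows from Lemma~\ref{grid} for $J$, since $\ell(r'+9)\ge\frac32(r+9)$ and $\frac32>2^{6/12}$.

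(R2) Suppose that a class, with a fixed prefix or suffix deleted, is $\cL(P')$ for a poset $P'$ in which $x$ still has range $r$, and that each word loses at most four jumps. If $\cL(P')$ is $c$-good, then the class is $(c/2)$-good.

\emph{Step 1: $\#D,\#U\le1$.} Write $D\subseteq\{d\}$ and $U\subseteq\{u\}$. A linear extension $n_1\cdots n_r$ of $N$ has slots $0,\dots,r$. The possible slots of $d,x,u$ form the lattice region
\[ \Pi=\{(p,q,t):0\le p\le q\le t\le r,\ p\le\lambda,\ t\ge\mu\}. \]
Here $n_{\lambda+1}$ is the first letter above $d$; we put $\lambda=r$ if there is none, and $\lambda=0$ if $d$ is absent. The number $\mu$ is defined dually. Fix the letters $n_{\lambda+1},n_\mu$ and the at most three sets $J_i$ into which they divide the word. The resulting class contains $\Pi\times\prod G(J_i)$ as a spanning subgraph, and $j(v)\le\sum j(v|_{J_i})+10$ on it. By Lemma~\ref{grid} it is enough to split $\Pi$ into paths with more than $r/4$ vertices.

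If $\mu-\lambda\ge r/2$, use the lines in the $q$ direction. Otherwise we may assume by symmetry that $\lambda>r/4$. For fixed $q$ we have a grid with sides $\min(q,\lambda)+1$ and $r-\max(q,\mu)+1$. It is large enough unless $\mu>r/2$ and $q\le r/4$. If $\mu>r/2$, the points with $q\le r/4$ form the product of a triangle and a path, and we use (\ref{tri}).

\emph{Step 2: $D$ and $U$ are chains.} We may assume $N\neq\emptyset$. Let $D=\{d_1<\dots<d_m\}$. Fix the first letter $u$ of $v$ that lies in $N$, and let $d_1,\dots,d_t$ be the elements below $u$. Fix also the longest prefix of $v$ of the form $d_1\cdots d_{t+2i}$. If $t+2i\ge m-1$, delete this prefix and make $u$ the least element of $N$. Then (R2) reduces the class to the case $\#D\le1$.

Otherwise put $y=d_{t+2i+1}$, and fix the first letter $z>y$ of $v$. Then $z$ precedes $x$, and $u$ precedes $z$ by the maximality of $i$. Fix the set $J\subseteq N$ of letters other than $y,u$ between the prefix and $z$. The letter $y$ slides freely through $u$ and $J$, so (R1) applies with $\ell=\#J+2$. Since (R1) loses nothing, induction reduces us to $\#D\le1$ at the cost of one factor $2$. Now treat $U$ dually.

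\emph{Step 3: the general case.} Call an ideal contained in $D\cup N$ \emph{plain} if no element of $D$ is loose in it. It then consists of a chain $C\subseteq D$ with a set $J\subseteq N$ above it. Let $\cD$ consist of $\emptyset$ and the ideals contained in $D\cup N$ that become plain on deleting a suitable maximal element $y$.

If $D\notin\cD$, then in each slab $x\in F$, and $I=C\cup J\cup\{y\}$ is not plain. Hence $y$ is loose in $I$, and it is incomparable with all of $J$. (For $y\in N$ this holds because $y$ is not above all of $C$.) So (R1) applies. By induction and duality we may assume that $D$ becomes a chain on deleting at most one element, and likewise $U$. Fixing the orders of $D$ and $U$ then loses at most four jumps, and (R2) leads to Step~2.
\end{proof}

A word with one jump has degree one in $G(P)$, so it must be an end of any Gray code. The next lemma shows that such words have the right signs.

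\begin{lemma}\label{ends}
Suppose that all elements of $P$ are loose and $|\sigma(P)|\le1$. At most two words have exactly one jump, and if there are two then $P$ is a disjoint union of two chains. Their signs can be completed to a list of two signs with sum $2\sigma(P)$.
\end{lemma}

\begin{proof}
A word with one jump is a chain $A$ followed by a chain $B$. Their least elements are the two minimal elements of $P$, and the word is determined by which comes first. If both orders occur, then the two principal filters are chains covering $P$. They are disjoint because all elements are loose.

Encode an arbitrary linear extension by the partition $\nu$, where $\nu_i$ letters of $A$ follow the $i$th letter of $B$. We obtain all partitions contained in a fixed one, and the sign relative to $AB$ is $(-1)^{|\nu|}$. When $\nu_2,\nu_4,\dots$ are fixed, the parts $\nu_{2i-1}$ range independently over intervals beginning at $\nu_{2i}$, so the signs sum to $0$ or $1$. Hence $\sigma(P)$ is zero or has the sign of $AB$. For two disjoint chains of sizes $p,q$ the sum is the Gaussian binomial coefficient at $-1$. It vanishes only if $pq$ is odd, and then $AB$ and $BA$ have opposite signs.
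\end{proof}

Say that $P$ is \emph{two-row} if $P-\{y,z\}$ is a chain for some $y<z$. The slots of $y$ and $z$ identify $A(P)$ with a region $\{(i,j):0\le i<a,\ 0\le j<b,\ i+j\ge d\}$, where $0\le d<\min(a,b)$. If $d>0$, then $y$ and $z$ share a slot exactly on the diagonal $i+j=d$. Giving $(i,j)$ the sign $(-1)^{i+j}$, we have
\begin{equation}\label{tworow}
\sigma(P)=(ab\bmod 2)-\bigl(1-2+\dots+(-1)^{d-1}d\bigr).
\end{equation}

\begin{lemma}\label{two}
A two-row poset with $|\sigma(P)|\le1$ has a Gray code.
\end{lemma}

\begin{proof}
By (\ref{tworow}), either $d\le1$, or $d=2$ and $ab$ is even, or $d=3$ and $ab$ is odd. In the first case use a Hamilton path of the rectangle starting at $(0,0)$. In the second, delete the three missing points from a Hamilton cycle of the rectangle, on which they are consecutive. In the third, for $a=b=5$ take
\[32,42,41,40,30,31,21,22,12,13,03,04,14,24,23,33,43,44,34.\]
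This path has edges on both far sides. We can therefore add two rows or columns at a time, splicing in the cycle around them.
\end{proof}

\section{An isoperimetric inequality.}\label{s:iso}

In this section $P$ has $n\ge2$ elements, all loose. Put $e=e(P)$, let $\Delta$ be the maximum degree of $A(P)$, and let $C$ denote various absolute constants. For $W\subseteq\cL(P)$, let $\partial W$ be the set of words outside $W$ with an $A(P)$-neighbor in $W$.

The use of the order polytope \cite{poly} to prove expansion of $A(P)$ is due to Karzanov and Khachiyan \cite{kk}. We need the logarithmic factor that is known for convex bodies \cite{klm}, and we include a short derivation.

\begin{lemma}\label{bm}
At least $\frac{\#W}{2n}\ln\frac e{\#W}$ edges of $A(P)$ leave any nonempty set $W$.
\end{lemma}

\begin{proof}
The order polytope $K\subseteq[0,1]^P$ is a union of simplices of volume $1/n!$, one for each linear extension. Let $B$ be the union of those for $W$. By the Brunn--Minkowski inequality, the subset $(1-t)B+tK$ of $K$ has volume at least $\mathrm{vol}(B)(e/\#W)^t$. Its points are within $\ell_\infty$-distance $t$ of $B$.

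Discard the points at which two different pairs of coordinates are each within $2t$; they have volume $O(t^2)$ as $t\to0$. A remaining point outside $B$ lies in a simplex adjacent to $B$, and its two transposed coordinates are within $2t$. Each edge leaving $W$ thus accounts for volume at most $2tn/n!$. Let $t\to0$.
\end{proof}

\begin{lemma}\label{rare}
If $j\ge1$ and $\Delta\ge Cj^4$, then at most $e\exp(-\Delta/8j^2)$ words have at most $j$ jumps.
\end{lemma}

\begin{proof}
First, a poset with at most $h$ elements has at most $(h+1)^{j+1}$ such words. Indeed, a word is determined by the list of first letters of its chains, since any other letter comes immediately after the last of the elements below it.

Let $j(v)\le j$ and $t=\lceil\Delta/4j^2\rceil$. There are at least $\Delta/2$ disjoint incomparable pairs, so some two chains of $v$ share at least $\Delta/2j^2$ of them. Take the $t$ of these pairs that are lowest in the earlier chain, and among them the pair $a\parallel b$ that is highest in the later chain. Call a letter \emph{high} if it is $\ge a$ and \emph{low} otherwise. The earlier chain ends with $t$ high letters, and the later one begins with $t$ low letters.

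Choose a shortest factor of $v$ that begins with $t$ high letters and ends with $t$ low ones. It has at most $2j$ runs of high or low letters, each of length at most $t$. So its length is at most $h=2jt$. Its first $t$ letters are incomparable with its last $t$, so rearranging it gives at least $2^t$ linear extensions. From any one of these we recover $v$ in at most $\Delta h^2(h+1)^{j+1}$ ways, because the rearranged factor contains a jump. The proportion of words $v$ is therefore at most $\Delta h^2(h+1)^{j+1}2^{-t}$. This is at most $\exp(-t/2)$ if $C$ is large.
\end{proof}

\begin{proposition}\label{trace}
Let $w\ge0$ be a function on $\cL(P)$ whose sum on every line is at most $1$. If $\#W\le e/2$, then
\[ \sum_{v\in W}w(v)\,j(v)^{-9}\le C\,\#\partial W. \]
\end{proposition}

\begin{proof}
Let $W_j=\{v\in W:j(v)\le j\}$. If this set is nonempty, Lemma~\ref{bm} gives
\[ 2n\Delta\,\#\partial W\ge\#W\ln(e/\#W)\ge\tfrac12\#W_j\ln(e/\#W_j). \]
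Using Lemma~\ref{rare} when $\Delta\ge Cj^4$, we get $\#W_j\le Cj^4n\,\#\partial W$ in all cases.

Through each $v\in W$ with exactly $j$ jumps choose a line as in Lemma~\ref{line}. Its vertices have at most $j+3$ jumps, so each lies on at most $2(j+3)$ chosen lines. Hence at most $2(j+3)\#\partial W$ chosen lines leave $W$, and at most $2(j+3)(2j^2/n)\#W_{j+3}$ are contained in $W$. The sum of $w$ over these $v$ is therefore at most $Cj^7\#\partial W$. Divide by $j^9$ and sum over $j$.
\end{proof}

\section{Tubes.}\label{s:tubes}

Consider a bipartite graph whose two classes have signs $\pm1$. A \emph{wiring} is a spanning subgraph $\Phi$ with all degrees $1$ or $2$, together with some vertex-disjoint \emph{switches}. A switch is a $4$-cycle whose edges are alternately in and out of $\Phi$. The vertices of degree $1$ are \emph{terminals}. The wiring is \emph{connected} if the union of $\Phi$ and the switches is connected.

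A connected wiring with exactly two terminals yields a Hamilton path. To see this, join the terminals by an auxiliary edge. As long as there are several cycles, some unused switch meets two of them, and exchanging its edges merges them. This gluing device is standard; see \cite{sta92,ver}.

Let $T$ be a finite connected bipartite graph with matching number $\nu(T)\ge1$. A \emph{tube} over $T$ is the product of $T$ with a path of consecutive integers, drawn from left to right. The copies of the path are \emph{tracks}, the copies of $T$ are \emph{layers}, and the edges within layers are \emph{rungs}.

A \emph{state} is a matching of $T$ with a sign on each edge, and its \emph{flux} is the sum of these signs. It defines a $2$-regular \emph{pattern} in the tube. An unmatched track is \emph{straight}, meaning that all its edges are used. An edge $tt'$ of sign $\varepsilon$ carries a \emph{zigzag}, which uses all rungs over $tt'$ and those edges of the two tracks whose left end has sign $\varepsilon$.

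A zigzag of sign $\varepsilon$ can be \emph{stopped} at any of its vertices of sign $\varepsilon$. We omit the rung there and continue both tracks straight to the right, so that the vertex becomes a terminal. By reflection, a zigzag of sign $\varepsilon$ can be \emph{started} at a terminal of sign $-\varepsilon$. In both cases the flux decreases by the sign of the terminal.

For a set $W$ of vertices, let $\tau(W)$ be the sum of the signs of its terminals. Summing signed degrees shows that the edges of $\Phi$ leaving $W$ have ends in $W$ whose signs total $2\sigma(W)-\tau(W)$. For a pattern of flux $f$, the edges from a layer $\ell$ to the next one have left ends totalling $\sigma(\ell)+f$. Now suppose that a graph with vertex set $V$ has been wired except for a gap in one tube, with fluxes $f$ and $f'$ to the left and right of the gap. These two counts give
\begin{equation}\label{count}
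f-f'=2\sigma(V)-\tau(V).
\end{equation}

\begin{lemma}\label{mix}
For all $\kappa,\Delta$ there is a number $\Lambda(\kappa,\Delta)$ with the following property. Let $T$ have maximum degree at most $\Delta$. Let $\alpha,\beta$ be states with at most $\kappa$ edges and the same flux $f$, where $|f|<\nu(T)$. Then a gap of at least $\Lambda$ layers between their patterns can be filled by a connected wiring without terminals.
\end{lemma}

\begin{proof}
We pass from $\alpha$ to $\beta$ through a number of states bounded in terms of $\kappa$. Each state is kept for a stretch of at least $3\Delta+2$ layers. In it we place a switch over each edge of $T$ that has a straight end. To make the switches disjoint, color the edges of $T$ properly with $\Delta$ colors and allot three layers to each color. There are three kinds of moves between states.

A \emph{slide} replaces $ab$ by $bc$ with the same sign, where $c$ is straight. Between two layers where the zigzag misses track $b$, the two patterns use the same edges, and we change from one to the other there.

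For the other two moves, let $aa'$ have sign $\varepsilon$, and let $a=t_0,t_1,\dots,t_m=b$ be a path with straight interior. Let $bb'$ be an edge disjoint from $aa'$, with $a',b'$ off the path. Stop the zigzag at $(a,i)$. Add the rung $t_0t_1$ in layer $i$, the rung $t_1t_2$ in layer $i+1$, the rung $t_2t_3$ in layer $i$, and so on. Delete the edges between these two layers on $t_1,\dots,t_{m-1}$. The last rung meets track $b$ in a vertex of sign $-\varepsilon$. If $b,b'$ are straight, we start a zigzag of sign $\varepsilon$ there; this is a \emph{leap}. If $bb'$ has sign $-\varepsilon$, we stop its zigzag there; this is a \emph{cancellation}.

For each track, its parts in the stretches before and after a move lie in one component of the wiring. For a slide or leap, the tracks involved are joined to one another by switches and zigzags in both stretches, and a path of $\Phi$ passes from one stretch to the other. For a cancellation they are all joined afterwards, both zigzags pass through, and any interior tracks are joined to the zigzags beforehand. Every vertex between the stretches is joined to one of them. Consequently the wiring is connected, provided that every track is straight in some state.

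Cancelling a closest pair of opposite edges repeatedly, we reach a state with $|f|$ edges of one sign. Call an edge of $T$ \emph{free} if both ends are straight. Any edge of the state can be transferred to any free edge by at most $\kappa$ leaps. Namely, take a shortest path between the two, and move each edge of the state that meets it to the place of the next, starting from the free end.

The rest is the usual reconfiguration of matchings (cf.\ \cite{ito}). Fix a maximum matching $\mu$, and consider its symmetric difference with the state. If a path component contains an edge of the state, then one of its end edges is in $\mu$, and we slide onto that edge. Otherwise, if the state is not yet contained in $\mu$, we use a free edge of $\mu$, which exists since $|f|<\#\mu$. Each step enlarges the intersection with $\mu$, so we reach a subset of $\mu$. Do the same from the right with $\beta$. Finally connect the two subsets by transfers, vacating each occupied edge at some time.
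\end{proof}

\begin{corollary}\label{term}
Let $T$ be as in Lemma~\ref{mix}. In a gap between two states with at most $\kappa$ edges, prescribe terminals of signs $\delta_1,\dots,\delta_m$ from left to right, where $m\ge1$. Suppose that their layers are at least $\Lambda+10$ from each other and from the ends. Let $f_0$ be the left flux and $f_i=f_{i-1}-\delta_i$. If $f_m$ is the right flux and all $|f_i|\le\min(\kappa,\nu(T))$, then the gap has a connected wiring with these terminals.
\end{corollary}

\begin{proof}
On the side of a terminal where $|f|$ is larger, use a state with edges of one sign that covers the track of the terminal. It exists because every vertex of $T$ is covered by some maximum matching. On the other side use this state without the covering edge. Fill each interval having $|f_i|<\nu(T)$ by Lemma~\ref{mix}.

If $|f_i|=\nu(T)$, then any state of that flux is a maximum matching, and it covers a given track after at most one slide. We can therefore choose the states at the terminals bounding this interval so that one slide at most is needed in it. All paths of $\Phi$ cross such an interval into a neighboring one, to which Lemma~\ref{mix} was applied.
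\end{proof}

We next close the ends of a tube. Suppose that $T$ is partitioned into paths with two or three vertices, called \emph{pieces}. In the last layer $h$ use the edges of the pieces, and join both ends of each piece to layer $h-1$. Pair the middle track of each three-vertex piece with one of its end tracks, and run a zigzag leftward from their rung in layer $h-1$. We call this a \emph{square closing}. It contains no cycle.

The same construction accommodates an extra track that ends in layer $h-1$ and is adjacent to an end of a piece: pair it with that end. A two-vertex piece can take one such track at each end, and a three-vertex piece can take one in all.

\begin{lemma}\label{brick}
For each $\kappa$ there is a number $d_0$ with the following property. Let $B$ be a product of two paths, each with more than $d_0$ vertices. Prescribe at most $\kappa$ terminals, at $\ell_\infty$-distance at least $d_0$ from each other and from the corners. If their signs sum to $2\sigma(B)$, then $B$ has a connected wiring with these terminals.
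\end{lemma}

\begin{proof}
View $B$ as a tube over a path. Put $\Lambda=\Lambda(\kappa+1,2)$ and $d_0=10(\kappa+1)(\Lambda+4)$. Call a layer \emph{busy} if it is first, is last, or contains a terminal. Between consecutive busy layers more than $\Lambda+4$ apart, reserve a gap of $\Lambda$ layers in the middle. This leaves at least two blocks of layers. Terminals in one block lie on tracks at least $d_0$ apart. In the end blocks they are also at least $d_0$ from the outer tracks.

In the first block use a square closing with at most one three-vertex piece, placed at the side. Start a zigzag at each terminal, on its own two-vertex piece. (In the first layer, the closing rung takes the place of the edges arriving from the left.) Treat the last block symmetrically. Enter each middle block with a state of the flux $f$ reached so far, made of $|f|$ edges away from the terminals of that block, and start a zigzag at each terminal. The fluxes agree across the last gap by (\ref{count}). Lemma~\ref{mix} fills all the gaps.
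\end{proof}

The tubes found in $G(P)$ have uneven ends. Fix a cut. A \emph{$y$-rail} is a nonempty intersection of a $y$-line with a slab $(J+y,z,F)$, where $y$ is maximal in $J+y$. We index its vertices by the position of $y$. The last vertex $byzf$ is its \emph{top}. Two $y$-rails whose bases differ by a transposition are joined by a rung at each common position. A \emph{band} is a sequence of two or more $y$-rails of one slab, with consecutive bases differing by a transposition. A rail is \emph{bare} if $J$ and $F$ are chains.

\begin{lemma}\label{close}
Let $\cR$ be a set of disjoint rails, each with at least three vertices, and suppose that its rails that are not bare are partitioned into bands. For each bare rail of $\cR$, with top $ayzb$, assume the following.
\begin{enumerate}
\item[(i)] If $y\parallel z$, then $azyb$ is the top of a $z$-rail of $\cR$.
\item[(ii)] If $y<z$, then $P-\{y,z\}$ is not a chain. If moreover $b=cb'$ with $c\parallel z$, then $ayczb'$ lies on a $y$-rail of $\cR$.
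\end{enumerate}
Then the top ends of $\cR$ can be wired without cycles, so that the wiring continues leftward as straight tracks and zigzags. Its terminals are words with one jump. Each zigzag joins two rails of the same letter that are consecutive in a band or have bases differing by an adjacent transposition. There are at most three zigzags for each band and each bare rail.
\end{lemma}

\begin{proof}
The tops of a band form a path. So do the two tops in (i), both of which belong to bare rails. If $y<z$ and $zb$ is a chain, then $ayzb$ has one jump; make it a terminal and leave its rail straight.

For each remaining bare rail, call the rail given by (ii) its \emph{target}. There are two cases. The target may have top $ayczb'$, at the same position as $ayzb$. Or it may have top $acyzb'$, one position higher. In the higher case $ac$ is not a chain, since $P-\{y,z\}$ is not. It follows that different rails have different targets.

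If a target is not bare, then one of its sets $J,F$ is a chain and its word on the other has one jump. So it is an end of its band. A bare target is at the same position. It either belongs to a pair from (i) or has the original rail as its own target. Join mutual targets, and append the other rails with a target at the same position to the path of that target.

Now split each path into two-vertex pieces and at most one three-vertex piece. If both ends of a band are higher targets, then $J$ becomes a chain on deleting either of two maximal elements. In that case $e(J)=2$ and the band has two rails. Hence the square closing accommodates all the lower rails. If a three-vertex piece contains a pair from (i), match its middle rail with the end that has the same letter.
\end{proof}

\section{Large posets.}\label{s:large}

Suppose from now on that Theorem~\ref{main} is false. There is then a sequence of posets $P$ with $|\sigma(P)|\le1$ and no Gray code, in which all elements are loose and $n=\#P\to\infty$.

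To avoid passing repeatedly to subsequences, fix a nonprincipal ultrafilter on the index set. All objects depend on the index, and assertions are meant for almost all indices. A \emph{constant} is independent of the index. A quantity is \emph{bounded}, or $O(1)$, if its absolute value is at most some constant. It is \emph{unbounded} if it exceeds every constant. If every choice of a member of a given family has a bounded (or unbounded) value, then this holds uniformly, as we see by choosing an extreme member.

Call a poset $N$ \emph{tame} if $s(N)$ is bounded. A tame poset has boundedly many linear extensions and boundedly many ideals of each size. If $Q-y$ is tame, then every $y$-line of $Q$ has $s(Q)+O(1)$ vertices, because an element incomparable with $y$ that $y$ cannot pass is loose in $Q-y$.

\begin{proposition}\label{struct}
One of the following holds.

\emph{(A)} $P$ is partitioned into a tame poset $N$ and a set $Q$ of one or two elements, and unboundedly many elements of $N$ are incomparable with all of $Q$.

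\emph{(B)} No $P-y$ is tame, and there are an integer $k$ and a cut whose slabs $(I,z,F)$ satisfy:
\begin{enumerate}
\item[(a)] If $|\#I-k|\le2$, then neither $I$ nor $F$ is tame.
\item[(b)] If $\#I>k$, then $I$ is not tame, but $I-y$ is tame for a maximal element $y$. On every $y$-rail of the slab, $y$ reaches positions unboundedly far below $k$. If $\#I<k$, the dual statement holds for $F$.
\item[(c)] For each constant $R$, boundedly many slabs have $\min(s(I),s(F))\le R$.
\item[(d)] The number of values taken by $\#I$ is at most a constant times the least value of $\max(s(I),s(F))$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume that (A) fails, so that no $P-y$ is tame. A \emph{tame pair} consists of a tame ideal $I_0$ and a tame filter $F_0$. Its \emph{excess} is $\#I_0+\#F_0-n$. Put $N=I_0\cup F_0$ and $Q=P-N$. Each element of $Q$ is incomparable with all of $I_0\cap F_0$. If this intersection is unbounded, then it contains an element loose in neither $I_0$ nor $F_0$. That element lies above $I_0-F_0$ and below $F_0-I_0$, so $N$ is tame.

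\emph{Case 1: no tame pair has excess at least $-2$.} Let $\rho_k$ be the least value of $s$ on the ideals of size $k$ and the filters of size $n-k-1$. Suppose that all $\rho_k$ are at most a constant $R$, and let $I_0$ be a largest ideal with $s(I_0)\le R$. Taking $k=\#I_0+1$ gives a tame pair of excess $-2$. So some $\rho_k$ is unbounded, and the cut $\{I:\#I\le k\}$ satisfies (B).

\emph{Case 2: some tame pair has unbounded excess.} Call the elements of $Q$ \emph{floaters}. There are at least three, since (A) fails. Let $C$ be the chain of elements of $N$ that are not loose in $N$ and are incomparable with all floaters. In every linear extension of $N$, the letters from $\min C$ to $\max C$ occupy the same positions $a+1,\dots,a+m$. Here $m=\#C+O(1)$, and $m-\#Q$ is unbounded. Put $k=a+\lfloor(m+\#Q)/2\rfloor$.

Let $\cD_1$ consist of the ideals that contain no floater, or just one floater which is maximal. Let $\cU_1$ consist of the ideals whose complement contains no floater, or just one floater which is minimal. These families are disjoint. We use the self-dual cut
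\[ \cD=\cD_1\cup\{I:\#I\le k,\ I\notin\cU_1\}. \]
In each slab both $I$ and $F$ contain a floater. If $|\#I-k|\le2$, then both contain unboundedly many elements of $C$, which gives (a). If $\#I>k$, then $I\in\cD_1$ and its floater $y$ can slide back to position $a+1$. This gives (b).

The first nonloose element of $N$ above $C$, if there is one, lies above a floater. So an ideal without floaters has at most $a+m+O(1)$ elements. With the dual bound, this shows that $\#I$ takes $O(m)$ values. Since $\max(s(I),s(F))\ge(\#C-1)/2$, we have (d).

If $s(F)\le R$, then $\#I>k$ and $I-y$ contains all but boundedly many elements of $C$. It is an ideal of $N$ of size $a+m+O(1)$, so there are boundedly many choices for it. The existence of such a slab also bounds the width of $P$, and hence the number of choices for $y$ and $z$. With its dual, this proves (c).

\emph{Case 3: neither case holds.} Fix a tame pair $(I_0,F_0)$ of bounded excess. Every tame ideal has size at most $\#I_0+O(1)$. Call it \emph{large} if its size is $\#I_0+O(1)$. Call it \emph{closed} if adding any minimal element of its complement destroys tameness.

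We claim that each large tame ideal $I$ lies in a closed one. If $I\cap F_0$ is unbounded, take the complement of the filter generated by $P-(I\cup F_0)$. Otherwise $I$ differs from $P-F_0$ by a bounded set. Add elements to $I$ one at a time, keeping it a tame ideal, and suppose that this never stops.

Let $b_1<b_2<\cdots$ be the nonloose elements of $F_0$. For each constant $q$, some tame ideal contains $I$ and $b_q$. In particular $b_1$ is above all but boundedly many elements of $I$. So $P$ has a chain $K$, containing the $b_i$, with bounded complement. Let $Q'$ be the set of elements incomparable with unboundedly many elements of $K$. Then $Q'$ is bounded and $P-Q'$ is tame. No $y\in Q'$ is above $b_1$, since $F_0$ is tame. No $y\in Q'$ is below $b_q$ for a constant $q$, since the ideal generated by $b_q$ is tame. Hence all of $Q'$ is incomparable with $b_1,\dots,b_q$ for some unbounded $q$. The complements of the filter and the ideal generated by $Q'$ now form a tame pair of unbounded excess. This contradiction proves the claim.

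Let $I,I'$ be large tame ideals. If both have bounded intersection with $F_0$, then their symmetric difference is bounded. The same is true if both intersections are unbounded. For then $I\cap I'\cap F_0$ contains an element $c$ that is loose in neither $I$ nor $I'$. Every element of $I\cup I'$ outside $F_0$ is below $c$, and so lies in both. Thus $I-I'$ and $I'-I$ are mutually incomparable subsets of the tame poset $F_0$, and their sizes differ by $O(1)$.

A tame ideal at bounded distance from a closed one is contained in it. Therefore at most two closed ideals suffice to contain all the large tame ideals, and dually for filters. So there is one constant $R$ such that every large tame ideal has $s\le R$ and size at most $\#I_0+R$, and every tame filter has size at most $\#F_0+R$. Note that $\#I_0$ is unbounded, since a bounded ideal is not closed. Put $k=n-\#F_0-R-4$ and
\[ \cD=\{I:\#I\le k\}\cup\{I:s(I-y)\le R\text{ for some maximal }y\in I\}. \]
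In each slab $k\le\#I\le k+O(1)$ and $s(I)>R$, so $I$ is not tame. If $\#I\le k+2$, then $F$ is too large to be tame. This gives (a), (b) and (d). There are boundedly many choices for $I-y$ when $\#I>k$, so (c) follows as in Case~2.
\end{proof}

\section{One or two floaters.}\label{s:two}

\begin{proposition}\label{caseA}
In case \emph{(A)} the poset $P$ has a Gray code.
\end{proposition}

\begin{proof}
If some $P-y$ is a chain, then $G(P)$ is a path. We exclude this case and, by Lemma~\ref{two}, the two-row case. Then $P$ is not a disjoint union of two chains, so at most one word has one jump. Let $C$ be the unbounded chain of elements that are not loose in $N$ and are incomparable with all of $Q$.

It suffices to wire $G(P)$ except for an unboundedly long gap in one tube of bounded degree, between states of bounded size. We require that everything be connected to the gap, and that only words with one jump be terminals. By Lemma~\ref{ends} we can then put one or two terminals in the gap, making two in all with sum $2\sigma(P)$. If we add two of opposite signs, let the first move the flux toward zero, or to $\pm1$ if it is zero. Equation (\ref{count}) and Corollary~\ref{term} complete the wiring.

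For $y\in Q$, adjoin a greatest element to $P$ and take the cut formed by the ideals with no element above $y$. Its $y$-rails are all the $y$-lines, so Lemma~\ref{close} closes their right ends. The dual lemma closes their left ends.

In each use below, the letter that blocks the sliding letter has boundedly many possible slots in $N$. Hence there are boundedly many slabs. In each slab, either there are boundedly many bases and we form bands by Lemma~\ref{grid}, or the bases fall into boundedly many unboundedly long lines of the other element of $Q$, which we use as bands. The resulting states thus have bounded size.

Suppose that $Q=\{y\}$, or that $Q=\{y,z\}$ with $y\parallel z$. All $y$-lines share an unbounded interval of positions. There they form a tube over $A(P-y)$, which has bounded degree. Closing both ends finishes this case.

Now let $Q=\{y<z\}$, so that $N$ is not a chain. Apply (\ref{tworow}) to each linear extension of $N$. Inserting the factor $yz$ gives the same sign in every slot, so $|\sigma(P)|=\frac12\#C\,|\sigma(N)|+O(1)$. Hence $\sigma(N)=0$.

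Describe a word by its restriction $L\in\cL(N)$ and the slots $p\le q$ of $y$ and $z$. Let $c_1$ be the third element of $C$, and let $c_2\in C$ be a large constant distance below $\max C$. Let $a$ and $b$ be their positions in $L$, and choose $c_2$ so that $b-a$ is even. We divide $\cL(P)$ into three regions:
\[ V_1:\ p<a,\qquad V_2:\ p\ge a,\ q\ge b,\qquad V_3:\ a\le p\le q<b. \]

The first region is $\cL(P_1)$, where $P_1$ has the added relation $y<c_1$. Its $z$-lines form a tube over $A(P_1-z)$, and we close both ends. The second is $\cL(P_2)$, where $P_2$ has the added relation $c_2<z$, with the $y$-lines cut off at $p=a$. It forms a tube over $A(P_2-y)$, and we close the right end. The hypothesis about chains in Lemma~\ref{close}(ii) holds because $N$ is not a chain and each of $y,z$ remains incomparable with two elements of $C$. The two letters of an added relation are never consecutive at the closed end of a bare rail. So the terminals have one jump in $P$ also.

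Fix $L$. On the track $(L,p=a-1)$ of $V_1$, choose a bounded positive number of widely spaced terminals in slots $q\ge b$. Choose their signs to lead from the left flux to the right flux, as in Corollary~\ref{term}. There is room if $c_2$ is far enough below $\max C$, since $V_1$ does not depend on $c_2$. Join each such terminal to the vertex $(L,a,q)$ in the first layer of $V_2$. Give $V_2$ a square closing on the left, with pieces along $z$-lines. We use boundedly many three-vertex pieces and put each of these vertices in its own two-vertex piece, where we start a zigzag.

By (\ref{tri}), $V_3$ splits into unboundedly long tubes $A(N)\times X_i$. Give them square closings, using Lemma~\ref{grid}. These have flux zero, since each layer has $\sigma=0$. Of any two consecutive vertices $(p,q)$ of $X_{i+1}$, one has its neighbor $(p-1,q)$ on $X_i$, one step further from the start. Also $X_0$ runs beside $V_1$. We can therefore join consecutive tubes, and the first tube to $V_1$, by pairs of edges of opposite signs. Take these edges widely spaced and far from the ends, with different pairs not interleaved. Order the pair meeting $V_1$ so that it first moves the flux of $V_1$ toward zero, or to $\pm1$.

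Corollary~\ref{term} now wires all these tubes and $V_1$. Only the gap in $V_2$ remains.
\end{proof}

\section{Bricks and hubs.}\label{s:bricks}

Assume now that (B) holds. By Lemma~\ref{two}, $P$ is not two-row. Take $d_0$ from Lemma~\ref{brick} with $\kappa=50$, and put $M=1000d_0$. Let the constant $R_0$ bound $s(I-y)$ and $s(F-y)$ in (b). The \emph{thickness} of a slab is $\min(s(I),s(F))$.

For each $I$ occurring in a slab, partition $\cL(I)$ into paths in a way depending only on $I$. If $\#I\ge k$ and $s(I-y)\le R_0$ for a maximal $y$, use the $y$-lines. (The element $y$ is unique because $I$ is not tame.) Otherwise use Proposition~\ref{long}. Treat $F$ dually. In a slab, the product of a path of $\cL(I)$ and a path of $\cL(F)$ is called a \emph{sheet}.

The $y$-lines just used have $s(I)+O(1)$ vertices and boundedly many jumps. So every sheet $Z$ has at least a positive constant times $s(I)s(F)2^{j(v)/24}$ vertices, for each $v\in Z$. Define the \emph{weight}
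\[ \omega(v)=\frac1{j(v)^9\max(s(I),s(F))}. \]
There is then a constant $\gamma_1>0$ such that, on a sheet $Z$ in a slab of thickness $\theta$,
\begin{equation}\label{heavy}
\omega(v)\ge\gamma_1\theta/\#Z.
\end{equation}

On an $x$-line, the words with $x\in I$ lie in one slab, and there are at most $\max(1,s(I))$ of them. The same holds for $F$. The words with $x=z$ have different values of $\#I$. By (d), the function $1/\max(s(I),s(F))$ therefore has bounded sums on lines. Proposition~\ref{trace} gives a constant $C_0$ such that
\begin{equation}\label{light}
\omega(W)\le C_0\,\#\partial W\qquad\text{if }\#W\le e(P)/2.
\end{equation}

Call a slab \emph{thin} if its thickness is less than $M/\gamma$. In the other slabs all the paths have at least $M$ vertices, and we cut them into segments with between $M$ and $2M-1$ vertices. A path from Proposition~\ref{long} is cut so that all segments but the last have $M$ vertices. A $y$-line is cut after each position divisible by $M$ that leaves at least $M$ vertices on both sides. A product of two segments is a \emph{brick}. Since $M$ is even, each sheet has at most four bricks of odd order.

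Two bricks are \emph{adjacent} if $M-1$ consecutive vertices along a grid line of one are joined in order, by edges of $G(P)$, to consecutive vertices along a grid line of the other. Neighboring bricks of a sheet are adjacent.

\begin{lemma}\label{ladder}
Two distinct bricks joined by an edge of $A(P)$ are adjacent.
\end{lemma}

\begin{proof}
Let their slabs be $(I,z,F)$ and $(I',z',F')$. An adjacent transposition changes just one prefix ideal, so $\#I$ and $\#I'$ differ by at most one. If they are equal, then the word on $I$ or the word on $F$ is unchanged. We let it run through its segment.

Otherwise the two words are, say, $bzaf$ and $bazf$, with $I'=I+a$. By duality assume $\#I'>k$. Let $y$ be the element given by (b) for $I'$. Since $I$ is not tame, $y\ne a$. So both $\cL(I)$ and $\cL(I')$ are partitioned into $y$-lines. The two lines in question differ by one position at the right end. Their segments through the given words share at least $M-1$ positions, and we let $y$ run through these.
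\end{proof}

It remains to deal with the thin slabs, which have $|\#I-k|\ge3$. We describe the construction for $\#I>k$; it is to be carried out dually for $\#I<k$ as well. ``Rail'' now refers to the element $y$ of (b). All rails contain a common unbounded interval of positions $[h,k]$, the \emph{shaft}. In a slab that is not thin, a \emph{row} is the product of a whole $y$-line of $I$ and one segment in $\cL(F)$. It is both a band of rails and a path of bricks.

Call two $y$-rails \emph{neighbors} if their bases are adjacent in $A(P-y)$. If a rail has $\#I\ge k+2$, then every word adjacent to its base is the base of a rail. To see this, insert $y$ in the shaft, away from the transposition. The resulting slab has $\#I'>k$, and $y$ has unbounded range in $I'$.

We \emph{absorb} all rails of thin slabs, and every row containing a neighbor of one of them. Join two absorbed rails if they are neighbors or are consecutive in a row. The components of this graph are \emph{hubs}. A neighbor of a rail of a hub that is not absorbed is an \emph{exit} of the hub. Absorbed rails have $\#I\ge k+2$, and exits have $\#I\ge k+1$.

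By (c) there are boundedly many absorbed rails. Their bases have boundedly many jumps, so there are boundedly many exits. Since $A(P-y)$ is connected and unbounded, each hub contains a row and has an exit. The left ends of the rails and exits of a hub are at boundedly differing positions, and so are the right ends. Thus, apart from boundedly many vertices, a hub is a tube over its graph $T$ of rails.

\begin{lemma}\label{hub}
Both ends of all hubs can be closed without cycles, so that the only terminals are words with one jump. The resulting states have $|f|\le\nu(T)-2$.
\end{lemma}

\begin{proof}
At the right ends apply Lemma~\ref{close} to all absorbed rails together. The bands are the rows and, in thin slabs, paths from Lemma~\ref{grid}. Condition (ii) holds by construction. In (i), the slab of $azyb$ cannot have $I=a$, because $a$ is a chain of size at least $k$. So it is the thin slab $(a+z,y,b)$, and (b) shows that $z$ is its sliding letter.

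The left end of a rail depends only on the first $h$ letters of its base. For a square closing it is therefore enough to partition the rails of a hub into paths, of at least two rails each, along which these letters are fixed. Write the rest of a base as $b\,z\,f$, and let $J'$ be the set of letters of $b$. If $F$ is not a chain, use the rows or Lemma~\ref{grid} for $F$. If $F$ is a chain and $J'$ is not, use Lemma~\ref{grid} for $J'$.

Call the remaining rails \emph{single}. They lie in thin slabs. For such a rail $bzf$ is not a chain. Otherwise, since $b$ contains an element not loose in $I-y$, the poset $P-y$ would be tame. So $z$ can be transposed with one or both of the letters beside it. These transpositions join the single rails into paths and cycles, and only the isolated ones remain to be placed. Each of them has a neighbor for which one of $J',F$ is a chain and the word on the other has one jump. That neighbor is an end of its path. It arises from no other single rail, since transposing its $z$ with a letter on the chain side keeps the jump on the other side. Append the isolated rail to it.

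At both ends, all but a few of the $M$ or more rails of a row lie in two-vertex pieces that are left straight. This gives the bound on the flux.
\end{proof}

On each hub choose a bounded sequence of rungs to its exits, called \emph{anchors}, as follows. First take one to each exit, with alternating signs. Then take further ones whose ends in the hub, regarded as terminals, bring the flux to that of the right closing. Place all anchors in the shaft, unboundedly far from each other and from its ends.

For each pair of exits of a hub we also install \emph{relays}, at bounded intervals along the whole tube. A relay consists of one brick on each of the two exits. To \emph{use} it is to join the hub to these two bricks by rungs of opposite signs. There are boundedly many hubs and exits. So we can give all anchors and relays disjoint intervals of positions, with all the bricks concerned distinct, and as widely spaced as Corollary~\ref{term} requires. By that corollary and Lemma~\ref{hub}, each hub has a connected wiring whichever relays are used, in either direction.

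Finally use Lemma~\ref{ends} to add at most two \emph{free ends}, so that with the terminals of Lemma~\ref{hub} there are two in all, with sum $2\sigma(P)$. A brick is \emph{marked} if it contains a free end or an end of an anchor. We arrange that it contains only one, at distance at least $d_0$ from its corners. The \emph{demand} $d(B)$ of a brick $B$ is $2\sigma(B)$, minus the sign of this vertex if $B$ is marked. Summing signed degrees over the hubs, wired with their anchors, gives
\begin{equation}\label{zero}
\sum_B d(B)=0.
\end{equation}

\section{The flow.}\label{s:flow}

Let $\Gamma$ be the graph whose nodes are the relays and the bricks that were not absorbed. Adjacent bricks are joined, and each relay is joined to its two bricks. Removing the absorbed rows breaks boundedly many sheets into smaller rectangles, which we call \emph{remnants}. From now on ``sheet'' means an unbroken sheet or a remnant. Each sheet is connected in $\Gamma$ and has at most four odd bricks.

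\begin{lemma}\label{sep}
Partition the nodes of $\Gamma$ into sets $U,S,U'$ with no edge between $U$ and $U'$. Let $S$ contain $s_1$ bricks. Then, after interchanging $U$ and $U'$ if necessary, $U$ contains at most $\#S/10$ whole sheets, and $U\cup S$ contains at most $3s_1+\#S/10$ marked bricks.
\end{lemma}

\begin{proof}
Assign each vertex of a brick of $\Gamma$ to that brick. Fix one exit of each hub, and assign each vertex of the hub to the brick on that exit nearest in position. Let $W$ be the set of vertices assigned to $U$. After an interchange we have $\#W\le e(P)/2$.

We claim that $\#\partial W=O(\#S+1)$. Consider an edge of $A(P)$ leaving $W$. If it joins two bricks, then it ends in a brick of $S$, by Lemma~\ref{ladder}. Among the edges at hubs, boundedly many transpose $y$ and $z$ at a top. Any other stays in the hub or joins it to an exit. The bricks assigned to its ends are then joined in $\Gamma$ by a path along exits and through at most one relay, at bounded distance in position. This path meets $S$, and each node of $S$ serves boundedly many such edges. This proves the claim. By (\ref{light}) there is a constant $C_1$ with
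\begin{equation}\label{C1}
\omega(W)\le C_1(\#S+1).
\end{equation}

Call an unbroken sheet \emph{strong} if its slab has thickness at least $40C_1/\gamma_1$, and call all other sheets \emph{weak}. By (\ref{heavy}) and (\ref{C1}), the number of strong sheets in $U$ is at most $\lfloor(\#S+1)/40\rfloor\le\#S/20$. By (c), the number of weak sheets and marked bricks is less than a constant $C_2$. The lemma follows if $\#S\ge20C_2$.

Suppose then that $\#S<20C_2$. Let $\rho$ be an exit or a rail of a weak sheet. We claim that the bricks on $\rho$ over an unbounded interval of the shaft cannot all lie in $U$. If they do, pass to an unbounded subinterval over which $S$ has no relay and no brick on any rail. Let $i$ be its middle position. Say that an unabsorbed rail is \emph{in $U$} if its brick at position $i$ is. This property passes from a rail to its unabsorbed neighbors. By means of the relays, it also passes from one exit of a hub to the others.

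Let $R$ be any constant. Walk from $\rho$ through neighboring rails until first reaching a slab of thickness at least $R$. This is possible because the rails met earlier have $\#I\ge k+3$ and are boundedly many, while $A(P-y)$ is connected and unbounded. All unabsorbed rails of the slab reached are in $U$. Take one of its original sheets $Z$. If $R$ is large, at least half of the rows of $Z$ are neither absorbed nor met by $S$, and these rows lie wholly in $U$. So $W$ contains a quarter of $Z$, and $\omega(W)\ge\gamma_1R/4$. For large $R$ this contradicts (\ref{C1}), which proves the claim.

Hence $U$ contains no weak sheet. Moreover, suppose that the brick of an anchor is in $U\cup S$. Then its exit meets a brick of $S$ in every unbounded interval of the shaft around the anchor. We can take these intervals disjoint, so there are at most $s_1$ such anchors. The free ends contribute at most $2s_1$ if $s_1\ge1$. If $s_1=0$ and $U$ contains a brick, then it contains the whole sheet of that brick. This sheet is strong, so $\#S/10\ge2$.
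\end{proof}

We need the following theorem of Win \cite{win}. \emph{Let $m\ge3$. If deleting any set $S$ of vertices from a connected graph leaves at most $(m-2)\#S+2$ components, then the graph has a spanning tree of maximum degree at most $m$.}

\begin{proof}[\normalfont\textbf{Proof of Theorem~\ref{main}}]
By Propositions~\ref{struct} and~\ref{caseA}, it remains to construct a Gray code in case (B).

First we find a spanning tree. Suppose that $t$ components of $\Gamma-S$ contain a whole sheet. Dividing them evenly between $U$ and $U'$ in Lemma~\ref{sep} gives $t\le\#S+1$. Any other component that contains a brick contains one next to a brick of $S$ in the same sheet, so there are at most $4\#S$ of these. At most $\#S$ components are lone relays. Thus $\Gamma-S$ has at most $6\#S+1$ components. It follows that $\Gamma$ is connected and has a spanning tree of maximum degree at most $8$.

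Next give each brick capacity $12$ and each relay capacity $1$. We seek an integer flow in $\Gamma$, within these node capacities, whose net outflow is $d(B)$ at each brick $B$ and zero at each relay. By (\ref{zero}) and the max-flow min-cut theorem, it is enough to check each partition $U,S,U'$ as in Lemma~\ref{sep}. The capacity of $S$ must be at least the sum of $|d|$ over one of $U\cup S$ and $U'\cup S$. A sheet meeting $U\cup S$ either meets $S$ or lies in $U$, and its odd bricks contribute at most $8$. By the lemma,
\[ \sum_{B\in U\cup S}|d(B)|\le8\Bigl(s_1+\frac{\#S}{10}\Bigr)+3s_1+\frac{\#S}{10}\le11s_1+\#S. \]
The right-hand side is the capacity of $S$, so the flow exists.

We now choose edges of $G(P)$. For each unit of flow from a brick $B$ to a brick $B'$, take an edge from a positive vertex of $B$ to a negative vertex of $B'$. For a unit through a relay, use the relay with the same signs. Take also two edges of opposite signs between any two bricks that are joined in the spanning tree or are consecutive along an exit.

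Each brick receives at most $24+2(8+2)+1<50$ terminals, and their signs sum to $2\sigma(B)$. For each edge there are at least $M/2-1$ candidates of the required sign. Fewer than $216d_0$ of them come closer than $d_0$ to a corner or to a terminal already chosen. So we can choose the edges one at a time to satisfy Lemma~\ref{brick}.

Give each brick and each hub its connected wiring, and add the chosen edges and the anchors. The result is a wiring of $G(P)$ with exactly two terminals. The anchors and the edges along exits connect the two bricks of every relay, so the spanning tree shows that the wiring is connected. Hence $G(P)$ has a Hamilton path, contrary to the choice of $P$.
\end{proof}

\end{document}
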